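\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}

\begin{document}

\title[Limit-interfaces of almost critical points]{Integrality of limit-interfaces for almost critical points of the Allen-Cahn energy with boundary contact energy}
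\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study almost critical points of the Allen-Cahn energy with a boundary contact term, on a smooth domain in a Riemannian manifold of any dimension. We assume that the energies are bounded, that the outer variations tend to zero, and that the inner variations are compact in a weak sense. We prove that equipartition of energy and integrality of the limit varifold hold up to the boundary, and we determine the parity of the density, also on the boundary. Examples show that neither assumption on the variations can be dropped and that the bound on the contact energy is sharp. This extends the theorem of Li, Parise and Sarnataro on exact solutions of the Neumann problem. As consequences we obtain the vanishing of the discrepancy conjectured by Kagaya and Tonegawa, integrality for chemical potentials bounded in $W^{1,1}$, and the modified De Giorgi conjecture on the Willmore functional in every dimension.
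\end{abstract}

\maketitle

\section{Introduction}
\label{S:intro}

Let $\Omega$ be a smooth domain of dimension $n\geq 2$ with outward unit normal $\nu$. In the van der Waals-Cahn-Hilliard theory, a two-phase fluid which interacts with the wall of its container has energy
\begin{equation}
\label{E:energy}
F_\ep(u):=E_\ep(u)+\int_{\partial\Omega}\sigma(u),\qquad E_\ep(u):=\int_\Omega\frac{\ep|\nabla u|^2}{2}+\frac{W(u)}{\ep}.
\end{equation}
Here $W$ is a double-well potential and $\sigma$ is the contact energy density \cite{Modica87}. We are interested in the limit as $\ep\to0$ of functions with bounded energy which satisfy
\begin{equation}
\label{E:AC}
-\ep\Delta u+\frac{W'(u)}{\ep}=f\quad\text{in }\Omega,\qquad \ep\frac{\partial u}{\partial\nu}+\sigma'(u)=0\quad\text{on }\partial\Omega,
\end{equation}
with as little control on the chemical potential $f$ as possible. There are two basic questions. Does the \emph{discrepancy} $\frac\ep2|\nabla u|^2-\frac1\ep W(u)$ tend to zero? Does the energy concentrate on an integral varifold?

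In the interior, Hutchinson and Tonegawa \cite{HT} answered both questions affirmatively for constant $f$. Tonegawa \cite{Tonegawa05} allowed $f$ to be bounded in $W^{1,p}$ with $p>n/2$; see also \cite{RT}. R\"oger and Sch\"atzle \cite{RS} assumed a bound on the diffuse Willmore energy $\ep^{-1}\int f^2$ and treated $n=2,3$, which proved a modified form of a conjecture of De Giorgi \cite{DeGiorgi} in these dimensions. For general $n$, Nguyen and Wang \cite{NW} require an $L^q$ bound on the diffuse mean curvature with $q>n-1$.

At the boundary, interfaces may accumulate on $\partial\Omega$ \cite{MNW}. For constant $f$ and $\sigma=0$, Li, Parise and Sarnataro \cite{LPS} proved that both answers are nevertheless affirmative up to the boundary of any smooth Riemannian domain. Their sequel \cite{LPS2} studies stable solutions of the Neumann problem. For $|\sigma'|\le c_0\sqrt{2W}$ with $c_0<1$, Kagaya and Tonegawa \cite{KT} derived the contact angle condition for the limit, but had to assume that the discrepancy vanishes on $\overline\Omega$. They conjectured that it does so under a geometric condition on $\Omega$, such as convexity \cite[Remark 2.4]{KT}.

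Our goal is a single theorem which covers these situations and plays for phase fields the role of Allard's integral compactness theorem \cite{Allard72}. Theorem \ref{T:main} gives equipartition and integrality up to the boundary for every $n$, every smooth domain and every contact energy in the range of \cite{KT}. It applies to \eqref{E:AC} as soon as
\[
\int_\Omega|f||\nabla u|\le C\quad\text{and}\quad \ep\int_\Omega f^2\to0,
\]
and also when $u$ is bounded and $f$ is bounded in $W^{1,1}$. Thus it proves the conjecture of Kagaya and Tonegawa with no condition on $\Omega$, lowers the exponent $p>n/2$ to $p=1$, and extends the theorem of R\"oger and Sch\"atzle to all dimensions. As far as we know, all three statements are new.

We now describe the two main difficulties. The first is the lower density bound. The works above obtain it from a monotonicity formula at the diffuse level, whose errors must be summable over all scales between $\ep$ and $1$. Under our assumptions the errors are small at each scale around most points, but they need not be summable, so the density ratio might decay slowly to zero. If it does, it spends very many scales near some value $\theta\in(0,1)$. A martingale estimate shows that at one of these scales the stress tensor is nearly a constant matrix times the energy measure. At such a scale the interface is flat and its sheets can be counted, so $\theta$ is an integer, a contradiction.

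The second difficulty is that the contact term could create a boundary layer of thickness $\ep$, in which Modica's gradient bound is not available. We exclude such a layer by a Liouville theorem in the half-space (Proposition \ref{P:Liouville}).

Several of our tools are borrowed. The estimate of the positive part of the discrepancy by a blow-up argument goes back to Chen \cite{Chen}. Lemma \ref{L:constancy}(i) is Allard's strong constancy lemma \cite{Allard86}, and our proof of the upper density bound follows De Philippis, De Rosa and Ghiraldin \cite{DDG}. The barriers and the count of contact points in the Liouville theorem are modelled on Savin's work \cite{Savin}. For \emph{stable} solutions, other short proofs of integrality are given in \cite{DRP} and in an appendix of \cite{LPS2}.

Section \ref{S:prelim} fixes the notation and contains two lemmas on measures. The results are stated in Section \ref{S:main}. Section \ref{S:scale} is devoted to the analysis at the scale $\ep$. We treat the interior in Section \ref{S:interior}, and the boundary in Section \ref{S:boundary}, where the proof is completed.

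\section{Notations and preliminaries}
\label{S:prelim}

\subsection{Ambient space}

Let $(\widetilde M,g)$ be a smooth Riemannian manifold of dimension $n\ge2$, let $\Omega\subset\widetilde M$ be open with smooth, possibly empty, boundary, and let $U\Subset\widetilde M$ be open. The subscript ``loc'' refers to compact subsets of $U$, which may meet $\partial\Omega$. Unless a measure is indicated, we integrate with respect to the volume $dv_g$ in $\Omega$ and to $\Hcal^{n-1}$ on $\partial\Omega$. We write $B_r(x)$ for geodesic balls, $B'_r$ for balls in $\R^{n-1}$, and $\omega_{n-1}$ for the volume of $B_1'$. The space of compactly supported $C^1$ vector fields in $U$ is $\mathfrak X_c(U)$, and $\mathfrak X_c^{tan}(U)$ consists of those tangent to $\partial\Omega$.

Near $\partial\Omega$ we use Fermi coordinates $(y,t)$, where $y\in\partial\Omega$ and $t$ is the distance to $\partial\Omega$, positive in $\Omega$. The divergence theorem, applied with an extension of $\nu$ of length at most one, gives
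\begin{equation}
\label{E:trace}
\int_{\partial\Omega}|w|\le\int_\Omega|\nabla w|+C(K)\int_\Omega|w|
\end{equation}
for all $w\in W^{1,1}$ which vanish outside a compact set $K\subset U$.

\subsection{Measures and varifolds}

We refer to \cite{EG} for $BV$ functions and to \cite{Simon} for varifolds. The trace of $u\in BV$ on $\partial\Omega$ is $Tu$. Hyperplanes are identified with the orthogonal projections onto them. An $(n-1)$-varifold $V$ has weight $\|V\|$ and first variation $\delta V(X)=\int\langle\Pi,\nabla X\rangle\,dV(x,\Pi)$. The class of integral varifolds is $\mathbf{IV}_{n-1}(U)$. The Besicovitch covering and differentiation theorems hold for small geodesic balls in compact sets \cite[2.8.9, 2.8.14]{Federer}.

\subsection{Double-well potential and contact energy}

As in \cite{LPS}, $W$ is smooth, vanishes at $\pm1$ and is positive elsewhere. It has a single critical point in $(-1,1)$, a non-degenerate maximum, and $W''(s)\ge\kappa>0$ for $|s|\ge\alpha$, where $\alpha\in(0,1)$. Put
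\[
G:=\sqrt{2W},\qquad h_0:=\int_{-1}^1G(s)\,ds,\qquad \bar s:=\max\{-1,\min\{s,1\}\}.
\]
On $[-1,1]$ the function $G$ is Lipschitz and comparable to $1-|s|$. We assume that $\sigma\in C^{1,1}_{loc}(\R)$ satisfies the condition of \cite{KT}:
\begin{equation}
\label{E:sigma}
|\sigma'|\le c_0G\quad\text{for some }c_0\in[0,1).
\end{equation}
The contact angle $\vartheta\in(0,\pi)$ is defined by $h_0\cos\vartheta=\sigma(1)-\sigma(-1)$.

We use two known facts about solutions of $\Delta v=W'(v)$ with $|v|\le1$ in Euclidean space. If $v$ is entire, then by Modica \cite{Modica85}
\begin{equation}
\label{E:Modica}
\tfrac12|\nabla v|^2\le W(v).
\end{equation}
If $v$ is a solution in $B_\rho(x)$ with $\rho\ge1$ and $|v(x)|\le\alpha$, then
\begin{equation}
\label{E:HT}
\int_{B_\rho(x)}\tfrac12|\nabla v|^2+W(v)\ge c(n,W)\rho^{n-1}.
\end{equation}
For bounded $\rho$ this follows from the gradient estimate. For large $\rho$ it is the interior density bound of \cite{HT} with $\ep=1/\rho$; see also \cite[Section 4.4]{LPS}.

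\subsection{Two lemmas on measures}

For a nonnegative measure $m$ on a ball $B\subset\R^k$, let
\[
\bd(m,B):=\sup\Big\{\int\Div Y\,dm:\ Y\in C^1_c(B;\R^k),\ |\nabla Y|\le1\Big\}.
\]

\begin{lemma}[Strong constancy]
\label{L:constancy}
\textup{(i)} If $m_j\ge0$, $m_j(B_2)\le C$ and $\bd(m_j,B_2)\to0$, then a subsequence of $m_j$ converges in total variation on $B_1$ to a multiple of Lebesgue measure.

\textup{(ii)} Let the functions $m_j\ge0$ be bounded in $L^1(B)$. Suppose that $\int m_j\Div Y_j\to0$ whenever the $C^1$ fields $Y_j$ are supported in a fixed compact subset of $B$, tend to zero uniformly and have uniformly bounded gradients. Then $\{m_j\}$ is precompact in $L^1(K)$ for each compact $K\subset B$.
\end{lemma}

\begin{proof}
(i) A subsequence converges weakly to a measure with zero gradient, that is, to a constant $c$. By the Hahn-Banach theorem, $\nabla m_j=\Div R_j$ for matrix-valued measures $R_j$ whose masses tend to zero. Since the total variation is lower semicontinuous, we may replace $m_j$ and $R_j$ by sufficiently fine mollifications and work in $B_{3/2}$. The functions $w_j=\Delta^{-1}\Div\Div R_j$ tend to zero as distributions, and also in measure by the weak $(1,1)$ estimate of Calder\'on and Zygmund. The functions $m_j-w_j$ are harmonic, so they converge to $c$ locally uniformly. Hence $(c-m_j)^+\to0$ locally in $L^1$, by bounded convergence. Now integrate $|m_j-c|=(m_j-c)+2(c-m_j)^+$ against a cutoff function.

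(ii) By (i), contradiction and scaling, for each $\delta>0$ there is $C_\delta$ such that
\[
\min_c\|m-c\|_{L^1(B_r(y))}\le\delta\, m(B_{2r}(y))+C_\delta\,\bd(m,B_{2r}(y))\qquad\text{for all }m\ge0.
\]
Let $0\ne z_j\to0$ and $r_j=2|z_j|$. Cover $K$ by balls $B_{r_j/2}(y_l)$ such that the balls $B_{2r_j}(y_l)$ split into $C(k)$ disjoint families. The sum of almost optimal fields over one family is a field $Y_j$ with $|Y_j|\le2r_j$ and $|\nabla Y_j|\le1$. The hypothesis therefore gives $\sum_l\bd(m_j,B_{2r_j}(y_l))\to0$. It follows that $\limsup_j\|m_j(\cdot+z_j)-m_j\|_{L^1(K)}\le C\delta$. As $\delta$ and $z_j$ are arbitrary, the Kolmogorov-Riesz criterion applies.
\end{proof}

The next lemma is a standard consequence of martingale orthogonality. Let $\mu$ be a finite measure on $\R^n$ and let $P$ be a matrix-valued Borel function with $|P|\le A$. For $x\in\spt\mu$ put
\[
\osc(x,t):=\frac{1}{\mu(B_{8\sqrt n\,t}(x))}\ \inf_{|P_0|\le A}\ \sup_\varphi\Big|\int\varphi\,(P-P_0)\,d\mu\Big|,
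\]
where $P_0$ is a constant matrix, $\varphi\in C^1_c(B_t(x))$ and $|\nabla\varphi|\le1/t$.

\begin{lemma}[Square function estimate]
\label{L:square}
$\displaystyle\int\sum_{j\in\mathbb Z}\osc(x,2^{-j})^2\,d\mu(x)\le C(n)A^2\mu(\R^n)$.
\end{lemma}

\begin{proof}
For each $\tau\in\{0,\frac13\}^n$, the cubes $2^{-j}([0,1)^n+z+(-1)^j\tau)$, $z\in\mathbb Z^n$, form nested partitions of $\R^n$. If $2^{-j}=8t$, every ball $B_t(x)$ lies in a cube $\mathcal Q$ of generation $j$ of one of these grids, and $\mathcal Q\subset B_{8\sqrt n\,t}(x)$. In that grid, let $P_j$ be the $\mu$-average of $P$ on the cubes of generation $j$, and let $\Delta_j=P_{j+1}-P_j$. Then $P-P_j=\sum_{l\ge0}\Delta_{j+l}$ in $L^2(\mu)$. On each cube of generation $j+l$, the function $\Delta_{j+l}$ has mean zero and $\varphi$ oscillates by at most $C2^{-l}$. Taking $P_0=P_j|_{\mathcal Q}$ and using the Cauchy-Schwarz inequality, we get
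\[
\osc(x,t)^2\le C\sum_{l\ge0}\frac{2^{-l}}{\mu(\mathcal Q)}\int_{\mathcal Q}|\Delta_{j+l}|^2\,d\mu.
\]
Integrate in $x$, sum over $j$ and $\tau$, and use $\sum_j\|\Delta_j\|^2_{L^2(\mu)}\le\|P\|_{L^2(\mu)}^2$.
\end{proof}

\section{Assumptions and main results}
\label{S:main}

\subsection{Assumptions}
\label{SS:assumptions}

Let $\ep_i\to0$ and $u_i\in H^1\cap L^\infty(\Omega\cap U)$. The energy density, the discrepancy and the stress tensor are
\[
e_i:=\frac{\ep_i|\nabla u_i|^2}2+\frac{W(u_i)}{\ep_i},\quad \xi_i:=\frac{\ep_i|\nabla u_i|^2}2-\frac{W(u_i)}{\ep_i},\quad S_i:=e_iI-\ep_i\nabla u_i\otimes\nabla u_i,
\]
all extended by zero outside $\Omega$. The outer and inner variations of $F_{\ep_i}$ at $u_i$ are
\begin{align*}
dF_i(\varphi)&:=\int_\Omega\Big(\ep_i\nabla u_i\cdot\nabla\varphi+\frac{W'(u_i)}{\ep_i}\varphi\Big)+\int_{\partial\Omega}\sigma'(u_i)\varphi,\\
\delta F_i(X)&:=\int_\Omega\langle S_i,\nabla X\rangle+\int_{\partial\Omega}\sigma(u_i)\Div_{\partial\Omega}X,\qquad X\in\mathfrak X_c^{tan}(U).
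\end{align*}
Write $\|\varphi\|_\ep^2:=\int_\Omega(\ep|\nabla\varphi|^2+\varphi^2/\ep)$. We make three assumptions. In the last two, the test functions and fields vanish outside a compact subset of $U$ which is independent of $i$.
\begin{itemize}
\item[(H1)] $\int_{\Omega\cap U}e_i\le E_0$. Unless $\sigma'=0$ outside $[-1,1]$, we also assume $\|u_i\|_{L^\infty}\le C_0$.
\item[(H2)] $dF_i(\varphi_i)\to0$ whenever $\|\varphi_i\|_{\ep_i}\le C$ and $|\varphi_i|\le C(1+|u_i|)$.
\item[(H3)] $\delta F_i(X_i)\to0$ whenever $X_i\in\mathfrak X_c^{tan}(U)$, $X_i\to0$ uniformly and $|\nabla X_i|\le C$.
\end{itemize}
Thus (H2) is a weak Palais-Smale condition, and (H3) is weaker than the bound $|\delta F_i(X)|\le C\sup|X|$ on the first variation. No rate of convergence is required. All three assumptions pass to subsequences.

As in \cite{LPS}, set $\mu_i:=h_0^{-1}e_i\,dv_g$ and define the associated varifolds by
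\[
V_i(\phi):=\int_{\{\nabla u_i\ne0\}}\phi\Big(x,I-\frac{\nabla u_i\otimes\nabla u_i}{|\nabla u_i|^2}\Big)\,d\mu_i.
\]
The gradient of $\int_{-1}^{\bar u_i}G$ is bounded by $e_i$, and $\int(u_i-\bar u_i)^2\le C\ep_i$. So a subsequence of $u_i$ converges in $L^1_{loc}$ to a function $u$ with values $\pm1$, which is locally $BV$ up to $\partial\Omega$. Let $M$ be the reduced boundary of $\{u=1\}$ in $\Omega\cap U$, with outward normal $\nu_M$. We fix a further subsequence along which
\[
\mu_i\to\mu,\qquad h_0^{-1}S_i\,dv_g\to P\mu,\qquad V_i\to V
\]
as measures, and the traces of $\bar u_i$ converge weakly-$*$ in $L^\infty(\partial\Omega\cap U)$ to some $\tilde u$. By lower semicontinuity, $\Hcal^{n-1}\mres M\le\mu$.

\subsection{Main result}

\begin{theorem}
\label{T:main}
Assume \eqref{E:sigma} and \textup{(H1)--(H3)}. Then $\tilde u=\pm1$ almost everywhere, the traces of $u_i$ converge to $\tilde u$ in $L^1_{loc}(\partial\Omega\cap U)$, and the following hold.
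\begin{itemize}
\item[(1)] (Equipartition of energy) $\xi_i\to0$ in $L^1_{loc}(\overline\Omega\cap U)$, and $\|V\|=\mu$.
\item[(2)] (Integrality up to the boundary) $V\in\mathbf{IV}_{n-1}(U)$.
\item[(3)] (Parity) For $\Hcal^{n-1}$-a.e. $x\in\overline\Omega\cap U$, the density $\Theta(x)$ of $V$ is odd if and only if either $x\in M$, or $x\in\partial\Omega$ and $\tilde u(x)\ne Tu(x)$.
\item[(4)] (First variation and contact angle) For every $X\in\mathfrak X_c^{tan}(U)$,
\[
\lim_{i\to\infty}\frac{\delta F_i(X)}{h_0}=\delta_\vartheta V(X):=\delta V(X)+\cos\vartheta\int_{\{\tilde u=1\}}\Div_{\partial\Omega}X\,d\Hcal^{n-1}.
\]
\end{itemize}
\end{theorem}

\begin{remark}[Sharpness]
\label{R:sharp}
Let $Q_0'=G(Q_0)$, $Q_0(0)=0$, be the heteroclinic solution. The following examples are Euclidean.

(a) \emph{One cannot allow $c_0=1$.} Let $\Omega=\{x_n>0\}$ and $\sigma'(s)=G(\bar s)$. Then $u_i=Q_0(x_n/\ep_i+a)$ solves \eqref{E:AC} with $f=0$. The limit is $\partial\Omega$ with density $h_0^{-1}\int_{Q_0(a)}^1G$, which can be any number in $(0,1)$.

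(b) \emph{One cannot drop} (H2). In $\Omega=\R^n$, the functions $u_i=Q_0(|x_n|/\ep_i+a)$ have $\delta F_i=0$, and the limit density can be any number in $(0,2)$. The constants $u_i=1-\sqrt{\ep_i}$ have $\delta F_i=0$ and $\ep_i\int_U f_i^2=O(1)$, while $\mu$ is a positive multiple of Lebesgue measure.

(c) \emph{One cannot drop} (H3). Distribute about $r_i^{1-n}$ round droplets of radius $r_i\to0$ evenly in $U$. Give each the profile $Q_0$, cut off at distance $r_i/2$ from its sphere, where $\ep_i\le r_i^2$. Then (H1) and (H2) hold, and again $\mu$ is a positive multiple of Lebesgue measure. Here $\int|f_i||\nabla u_i|=O(1/r_i)$, which may diverge as slowly as we wish.
\end{remark}

\subsection{Consequences}

\begin{corollary}
\label{C:PDE}
Let $u_i\in C^2(\overline\Omega\cap U)$ satisfy \textup{(H1)} and solve \eqref{E:AC} in $U$ with $\ep=\ep_i$ and $f=f_i$, where $\sigma$ satisfies \eqref{E:sigma}. Then Theorem \ref{T:main} applies in each of the following cases.
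\begin{itemize}
\item[(a)] $\int|f_i||\nabla u_i|\le C$ and $\ep_i\int f_i^2\to0$.
\item[(b)] $\|u_i\|_{L^\infty}+\|f_i\|_{W^{1,1}(\Omega\cap U)}\le C$. If moreover $f_i\rightharpoonup f$ weakly in $W^{1,1}$, then $h_0\delta_\vartheta V(X)=\int_\Omega u\Div(fX)$ for all $X\in\mathfrak X_c^{tan}(U)$.
\item[(c)] $\ep_i^{-1}\int f_i^2\le C$. In this case $\delta_\vartheta V(X)=-\int H\cdot X\,d\|V\|$ for all $X\in\mathfrak X_c^{tan}(U)$, where $h_0\int|H|^2d\|V\|\le\liminf\ep_i^{-1}\int f_i^2$.
\end{itemize}
\end{corollary}

\begin{proof}
We have $\Div S_i=f_i\nabla u_i$, and $S_i(X,\nu)=X\cdot\nabla\sigma(u_i)$ on $\partial\Omega$ for tangential $X$. Hence
\[
dF_i(\varphi)=\int_\Omega f_i\varphi,\qquad \delta F_i(X)=-\int_\Omega f_i\,X\cdot\nabla u_i .
\]
Since $|dF_i(\varphi)|\le(\ep_i\int f_i^2)^{1/2}\|\varphi\|_{\ep_i}$, case (a) follows. Case (c) is contained in (a), and
\[
|\delta F_i(X)|^2\le\Big(\ep_i^{-1}\int f_i^2\Big)\int\ep_i|\nabla u_i|^2|X|^2.
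\]
By (1), the last integral tends to $h_0\int|X|^2d\|V\|$, and the Riesz representation theorem gives $H$.

In case (b), $f_i$ and $u_if_i$ are precompact in $L^1_{loc}$. The test functions in (H2) are bounded and tend to zero in measure, so (H2) holds. Moreover, $\delta F_i(X)=\int_\Omega(u_if_i\Div X+u_i\nabla f_i\cdot X)$. For $X_i$ as in (H3), $\Div X_i\to0$ weakly-$*$ in $L^\infty$, so (H3) holds. The same formula identifies the limit.
\end{proof}

\begin{remark}
For constants $f_i=\lambda_i\to\lambda$, case (b) gives $h_0\delta_\vartheta V(X)=2\lambda\int_MX\cdot\nu_M\,d\Hcal^{n-1}$. With $\sigma=0$ we recover the equipartition, integrality and free boundary statements of \cite[Theorem 3.3]{LPS}, and obtain in addition the parity on $\partial\Omega$. With general $\sigma$, we see that hypothesis (A6) of \cite[Theorem 3.2]{KT}, the vanishing of the discrepancy, follows from the other hypotheses there.

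For constant $f_i$ it is also known that $\tilde u\in BV_{loc}$ and that the transition regions converge in the Hausdorff sense \cite{HT,KT,LPS}. We do not claim these properties under (H1)--(H3). The second one is false in this generality, because one may add a droplet of vanishing energy.
\end{remark}

\begin{corollary}[Modified De Giorgi conjecture]
\label{C:Willmore}
Let $\Omega\subset\R^n$ be open, $n\ge2$, and $W(s)=\frac14(1-s^2)^2$. Let $A\subset\Omega$ be open with $C^2$ boundary in $\Omega$. If $u_i\in W^{2,2}_{loc}(\Omega)$ and $u_i\to2\cdot\mathbf 1_A-1$ in $L^1_{loc}(\Omega)$, then
\[
\liminf_{i\to\infty}\Big[E_{\ep_i}(u_i)+\frac1{\ep_i}\int_\Omega\Big(\ep_i\Delta u_i-\frac{W'(u_i)}{\ep_i}\Big)^2\Big]\ge h_0\int_{\partial A\cap\Omega}(1+|H_{\partial A}|^2)\,d\Hcal^{n-1}.
\]
\end{corollary}

Together with the recovery sequences of Bellettini and Paolini \cite{BP}, this gives the $\Gamma$-convergence theorem of \cite{RS} in all dimensions.

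\begin{proof}
We may assume that the bracket converges to a finite limit. Then $u_i\in W^{2,2}_{loc}\cap L^6_{loc}$, so on a given $U\Subset\Omega$ we may take $u_i$ smooth, by mollification. Corollary \ref{C:PDE}(c) yields an integral varifold with $\|V\|\ge\Hcal^{n-1}\mres\partial A$ in $U$, and bounds $h_0\int_U(1+|H|^2)\,d\|V\|$ by the left hand side. By \cite[Theorem 1]{Menne}, an integral varifold of locally bounded first variation is almost covered by countably many $C^2$ submanifolds, on each of which its mean curvature agrees almost everywhere with the classical one. Two $C^2$ hypersurfaces have the same mean curvature vector almost everywhere on their intersection. So $H=H_{\partial A}$ a.e. on $\partial A\cap U$, and we let $U\uparrow\Omega$.
\end{proof}

\section{Estimates at the scale $\ep$}
\label{S:scale}

Replacing $(\ep_i,W,\sigma)$ by $(\ep_i/h_0,W/h_0^2,\sigma/h_0)$, we assume from now on that $h_0=1$. The limits in Section \ref{SS:assumptions} have been fixed, so we may pass to further subsequences freely.

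\subsection{Regularization}

\begin{proposition}
\label{P:regularization}
Let $U'\Subset U$ be open. There are functions $v_i$ with values in $[-1,1]$ such that
\begin{equation}
\label{E:close}
\int_{\Omega\cap U'}\ep_i|\nabla(u_i-v_i)|^2+\frac{(u_i-v_i)^2+|W(u_i)-W(v_i)|}{\ep_i}\to0
\end{equation}
and which solve weakly
\begin{equation}
\label{E:regular}
-\ep_i^2\Delta v_i+W'(v_i)=q_i\ \text{ in }\Omega\cap U',\qquad\ep_i\partial_\nu v_i+\sigma'(v_i)=0\ \text{ on }\partial\Omega\cap U',
\end{equation}
where $|q_i|\le C$ and $\int q_i^2/\ep_i\to0$.
\end{proposition}

\begin{proof}
We omit the index $i$.

\emph{Step 1: truncation.} Let $\zeta\in C^1_c(U)$. We apply (H2) to $\zeta^2\psi(u)$, where $\psi=0$ on $[-1,1]$ and $|\psi|\le CG$. The term containing $\nabla\zeta$ is then $O(\ep)$. If $\sigma'=0$ outside $[-1,1]$, take $\psi(s)=s-\bar s$. By convexity $W'\psi\ge W$ for $|s|>1$, so
\[
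dF(\zeta^2\psi(u))\ge\int_{\{|u|>1\}}\zeta^2e-C\ep.
\]
Otherwise $|u|\le C_0$, and we take $\psi(s)=\operatorname{sign}(s)G(s)$ for $|s|>1$. For $1<|s|\le C_0$ we have $C^{-1}\le\psi'\le C$, $W'\psi=2\psi'W$ and $|\sigma'\psi|\le c_0\psi^2$. Using \eqref{E:trace} for $\zeta^2\psi(u)^2$ and the inequality $G(u)|\nabla u|\le e$, we find
\[
dF(\zeta^2\psi(u))\ge2(1-c_0)\int_{\{|u|>1\}}\zeta^2\psi'(u)e-C\ep.
\]
In both cases the energy in $\{|u|>1\}$ tends to zero locally. So \eqref{E:close} holds with $\bar u$ in place of $v$, on every $U'\Subset U$. By \eqref{E:trace}, $u-\bar u\to0$ in $L^2_{loc}(\partial\Omega\cap U)$.

\emph{Step 2: minimization.} Among the $H^1$ functions equal to $\bar u$ outside $U'$, minimize
\[
J(v):=\int_{\Omega\cap U}\Big(\frac{\ep|\nabla v|^2}2+\frac{W(\bar v)}\ep+\frac{\Lambda(v-\bar u)^2}{2\ep}\Big)+\int_{\partial\Omega\cap\overline{U'}}\sigma(\bar v).
\]
The functions $W(\bar s)$ and $\sigma(\bar s)$ have Lipschitz derivatives. By \eqref{E:trace} for $\varphi^2$ and Young's inequality, we can fix $\Lambda$, independent of $i$, such that $(dJ(v+\varphi)-dJ(v))(\varphi)\ge\frac12\|\varphi\|_\ep^2$. So there is a unique minimizer $v$. Truncation does not increase $J$, hence $|v|\le1$, and \eqref{E:regular} holds with $q=\Lambda\varphi$, where $\varphi:=\bar u-v$. Furthermore,
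\[
\frac12\|\varphi\|_\ep^2\le dJ(\bar u)(\varphi)=\int_\Omega\Big(\ep\nabla\bar u\cdot\nabla\varphi+\frac{W'(\bar u)}\ep\varphi\Big)+\int_{\partial\Omega}\sigma'(\bar u)\varphi .
\]
The right hand side is at most $C\|\varphi\|_\ep$, so $\|\varphi\|_\ep\le C$. On $\{|u|>1\}$ we have $W'(u)\varphi\ge0=W'(\bar u)\varphi$. With Step 1, this shows that the right hand side is at most $dF(\varphi)+o(1)$. Thus $\|\varphi\|_\ep\to0$ by (H2). Since $G$ is Lipschitz on $[-1,1]$, all the claims follow.
\end{proof}

Replacing $u_i$ by $v_i$ changes $e_i$, $\xi_i$, $S_i$ and the traces by $o(1)$ in $L^1_{loc}$. It therefore preserves (H1), (H3) and the limits $u,\tilde u,\mu,P$ in $U'$. \emph{Until the final proof in Section \ref{S:boundary}, we write $u_i$ and $U$ for $v_i$ and $U'$.} After dilation by $1/\ep_i$, \eqref{E:regular} is a Neumann problem with bounded data. Its solutions are H\"older continuous with every exponent below one, hence so are the Neumann data. Elliptic estimates then give
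\begin{equation}
\label{E:C1}
\ep_i|\nabla u_i|+\ep_i^{3/2}[\nabla u_i]_{C^{1/2}}\le C,\qquad\text{and so}\quad\ep_ie_i\le C,
\end{equation}
on compact subsets of $\overline\Omega\cap U$.

\begin{lemma}[Energy near the wells]
\label{L:tail}
For compact $K\subset U$ and $0<b<1-\alpha$,
\begin{equation}
\label{E:tail}
\limsup_{i\to\infty}\mu_i(K\cap\{|u_i|\ge1-b\})\le C(K)\,b.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi$ be the odd continuous function which equals $s-1$ on $[1-b,1]$ and is linear on $[-1+b,1-b]$. Then $|\psi|\le\min\{b,CG\}$. Testing \eqref{E:regular} with $\zeta^2\psi(u_i)/\ep_i$, where $\zeta$ is a cutoff for $K$, gives
\[
\int_\Omega\zeta^2\Big(\ep_i\psi'(u_i)|\nabla u_i|^2+\frac{W'(u_i)\psi(u_i)}{\ep_i}\Big)\le Cb+C\ep_i+C\Big(\int\frac{q_i^2}{\ep_i}\Big)^{1/2}.
\]
Where $|u_i|\ge1-b$, the bracket on the left is at least $e_i$ almost everywhere. Elsewhere it is at least $-Cb\,e_i$, because $W'\psi\ge0$ for $|s|\ge\alpha$ and $|W'\psi|\le CbW$ for $|s|\le\alpha$.
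\end{proof}

\subsection{A Liouville theorem in the half-space}

\begin{proposition}
\label{P:Liouville}
There is $\eta_0=\eta_0(n,W)>0$ with the following property. Let $v\in C^1(\{x_n\ge0\})$ satisfy $|v|\le1$, $\Delta v=W'(v)$ for $x_n>0$, and $\partial_nv=\sigma'(v)$ for $x_n=0$. Suppose that for some $H>0$,
\begin{equation}
\label{E:thin}
\int_{B'_R\times(H,\infty)}\tfrac12|\nabla v|^2+W(v)\le\eta_0R^{n-1}\qquad\text{for all }R>0.
\end{equation}
Then $v\equiv1$ or $v\equiv-1$.
\end{proposition}

\begin{proof}
In this proof $c$ and $C$ depend only on $n$ and $W$. Let $\Sigma=\{|v|\le\alpha\}$. Let $L(R)$ be the supremum of $x_n$ on $\Sigma\cap\{|x'|\le R\}$, or zero if this set is empty.

\emph{Step 1: behavior at infinity.} If $x\in\Sigma$ and $x_n\ge2H+2$, then \eqref{E:HT} in $B_{x_n/2}(x)$ and \eqref{E:thin} give $c\,x_n^{n-1}\le\eta_0(|x'|+x_n)^{n-1}$. For small $\eta_0$ this forces $x_n\le|x'|$. Thus $L(R)\le R$ for large $R$, and $\Sigma$ misses the connected set $\{x_n>\max(2H+2,|x'|)\}$. The two signs are treated alike, so assume that $v>\alpha$ there. Since $\Delta(1-v)\ge\kappa(1-v)$ in $\{v>\alpha\}$, the function $1-v$ decays exponentially in the distance to $\{v\le\alpha\}\cup\{x_n=0\}$. Also $v>-1$ everywhere, by the strong maximum principle and Hopf's lemma, because $\sigma'(-1)=0$.

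\emph{Step 2: barriers.} Fix $\phi\in C^\infty([-1,1])$ with $\phi>0$ on $[-1,0]$, $\phi(1)<0$, and $\phi'\ge4n(1+\max_{[-1,1]}G)$ for $|s|\ge\alpha$. For large $\rho$, the function $2W+\phi/\rho$ has a first zero $s_\rho\in(\alpha,1)$. This zero is simple, and $1-s_\rho$ is comparable to $\rho^{-1/2}$. The solution of
\[
Q'=\sqrt{2W(Q)+\phi(Q)/\rho},\qquad Q(0)=0,
\]
increases from $-1$ to $s_\rho$ on an interval $[-\ell_-,\ell_+]$, where $\ell_\pm\to\infty$ and $\ell_\pm=O(\log\rho)$. Set $Q=s_\rho$ on $[\ell_+,\infty)$, and define the $C^{1,1}$ function $\Phi_z(x):=Q(\rho-|x-z|)$ for $|x-z|\le\rho+\ell_-$. Where $\Phi_z<s_\rho$,
\begin{equation}
\label{E:barrier}
\Delta\Phi_z-W'(\Phi_z)=\frac{\phi'(\Phi_z)}{2\rho}-\frac{(n-1)Q'}{|x-z|}.
\end{equation}
This is $O(1/\rho)$, and it is at least $c/\rho$ where $|\Phi_z|\ge\alpha$. In the inner ball the left hand side equals $-W'(s_\rho)>0$.

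Suppose that $z_n\ge\rho$, that $\Phi_z\le v$ on the common domain, and that equality holds at $x$. Then $\Phi_z(x)>-1$. If $x_n=0$, then $\Phi_z(x)\le0$, so $Q'\ge G(Q)$ there, and for large $\rho$
\[
\sigma'(v(x))=\partial_nv(x)\ge\partial_n\Phi_z(x)\ge\frac{\rho}{\rho+\ell_-}G(v(x))>c_0G(v(x)).
\]
This contradicts \eqref{E:sigma}. If $x_n>0$ and $|v(x)|\ge\alpha$, then $v-\Phi_z$ is strictly superharmonic near its minimum point $x$, which is also impossible. Therefore
\begin{equation}
\label{E:contact}
x\in\Sigma,\qquad\big||x-z|-\rho\big|\le C,\qquad|\nabla\Phi_z(x)|\ge c.
\end{equation}

\emph{Step 3: $L$ is bounded.} Suppose not. As $L(R)/R$ is bounded for large $R$, there are arbitrarily large $R$ with $L(R')/R'\le2L(R)/R$ for all $R'\ge R$. Fix a large such $R$, and write $L=L(R)$ and $\rho=R^2/L\ge R$. Choose $p=(p',L)\in\Sigma$ with $|p'|\le R$.

For $a\in B'_{R/2}(p')$ consider the centers $z=(a,\rho+s)$. For large $s$ we have $\Phi_z<v$ by Step 1. For $s=L/2$ we have $|p-z|^2\le\rho^2-R^2/2$, so $\Phi_z(p)\ge Q(L/4)>\alpha\ge v(p)$. Decreasing $s$ from infinity, we thus reach a first center $z_a$, with $s>L/2$, for which there is a contact point $x_a$. By \eqref{E:contact} and the choice of $R$,
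\[
\frac L2-C+\frac{L|x_a'-a|^2}{2R^2}\le(x_a)_n\le2L\max\{1,|x_a'|/R\}.
\]
Since $L$ is large, it follows that $(x_a)_n>H+4$ and $|x_a'|\le7R$.

In $B_4(x_a)$ the function $w=v-\Phi_{z_a}$ is nonnegative, vanishes at the center, and satisfies $|\Delta w|\le Cw+C/\rho$ by \eqref{E:barrier}. Harnack's inequality and the gradient estimate give $|\nabla w|\le C/\rho$ in $B_2(x_a)$. Suppose that another contact point $x_{\hat a}$ lies in $B_2(x_a)$. At that point $\nabla v=\nabla\Phi_{z_{\hat a}}$, so $|\nabla\Phi_{z_a}-\nabla\Phi_{z_{\hat a}}|\le C/\rho$. By \eqref{E:contact}, the directions of $z_a-x_{\hat a}$ and $z_{\hat a}-x_{\hat a}$ differ by at most $C/\rho$, and both vectors have length $\rho+O(1)$. Hence $|a-\hat a|\le C$.

A $2C$-separated set of points $a$ therefore produces at least $cR^{n-1}$ disjoint balls $B_1(x_a)$ in $B'_{8R}\times(H,\infty)$. Each carries energy at least $c$, by \eqref{E:HT}. This contradicts \eqref{E:thin} if $\eta_0$ is small.

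\emph{Step 4: sliding.} By Steps 1 and 3, $v\to1$ uniformly as $x_n\to\infty$. Let $\mathcal F$ be the closure in $C^1_{loc}$ of the horizontal translates of $v$. It is compact, and its members solve the same problem and tend to $1$. Suppose that $m:=\inf v<1$. Some member of $\mathcal F$ attains the value $m$, so $m>-1$ as in Step 1.

By \eqref{E:sigma} we can choose a small $\delta>0$ with $2W(m)-\delta>\sigma'(m)^2$. Let $(s_-,s_+)$ be the component of $\{2W>\delta\}$ containing $m$; we may assume $\alpha<\pm s_\pm<1$. Now let $Q$ be a $C^{1,1}$ function on $\R$ which increases from $s_-$ to $s_+$ on a bounded interval, solving $Q'=\sqrt{2W(Q)-\delta}$, and is constant on either side. As $s_-<m<s_+<1$, there is a least $s$ such that $Q(x_n-s)\le v$ everywhere. For this $s$, some $\tilde v\in\mathcal F$ touches $Q(x_n-s)$ from above, at a point where $Q\ge m>s_-$.

On the connected set where $Q(x_n-s)>s_-$, this function is a subsolution. Since $\tilde v\to1>s_+$, the strong maximum principle excludes an interior contact point. At a boundary contact point the common value is $Q(-s)$. This equals $m$, because $Q(-s)\le v$ everywhere. Then $\sigma'(m)=\partial_n\tilde v\ge\sqrt{2W(m)-\delta}$, a contradiction. So $v\equiv1$.
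\end{proof}

\subsection{Estimates for the discrepancy function}

\begin{proposition}[No boundary layer]
\label{P:layer}
For every $L>0$, the functions $y\mapsto\max_{0\le t\le L\ep_i}\ep_ie_i(y,t)$ tend to zero locally in measure on $\partial\Omega\cap U$. In particular, $|u_i|\to1$ locally in measure on $\partial\Omega\cap U$, and $\mu_i(K\cap\{t\le L\ep_i\})\to0$ for compact $K\subset U$.
\end{proposition}

\begin{proof}
The last assertions follow from the first and \eqref{E:C1}. Suppose that the first fails. Then, along a subsequence, the maximum is at least $\delta>0$ on sets $A_i$ of measure at least $\delta$, contained in a compact subset of a coordinate ball $D\Subset\partial\Omega\cap U$.

We may assume that $\mathcal E(H):=\lim_i\mu_i(D\times(0,H\ep_i))$ exists for all $H\in\N$. This is a bounded nondecreasing sequence. Given $\eta>0$, fix $H$ with $\sup\mathcal E-\mathcal E(H)<\eta$. If $H_i\to\infty$ slowly enough, then $H_i\ep_i\to0$ and $\mu_i(D\times(H\ep_i,H_i\ep_i))<\eta$ for large $i$. Apply the Hardy-Littlewood maximal inequality to the functions
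\[
\mathbf 1_D(y)\int_{H\ep_i}^{H_i\ep_i}e_i(y,t)\,dt\qquad\text{and}\qquad\mathbf 1_D(y)\int_0^{H_i\ep_i}\frac{q_i(y,t)^2}{\ep_i}\,dt.
\]
We find $y_i\in A_i$ at which the first maximal function is at most $C\eta/\delta$ and the second tends to zero.

Dilate by $1/\ep_i$ about $(y_i,0)$. The dilated $q_i$ tend to zero locally in $L^2$. By \eqref{E:C1}, after a linear change of the variable $y$, a subsequence of the dilated $u_i$ converges locally in $C^1$ to a solution $v$ of the problem in Proposition \ref{P:Liouville}. It satisfies \eqref{E:thin} with $C\eta/\delta$ in place of $\eta_0$, where $C$ depends only on the chart. For small $\eta$ we conclude that $v\equiv\pm1$. This contradicts $y_i\in A_i$.
\end{proof}

\begin{proposition}
\label{P:xi}
$\xi_i^+\to0$ in $L^1_{loc}(\overline\Omega\cap U)$.
\end{proposition}

\begin{proof}
Fix a compact $K\subset U$ and $\delta>0$. There is $L$ such that, for large $i$, we have $\ep_i\xi_i(x)\le\delta$ at every $x\in K\cap\Omega$ with
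\[
\dist(x,\partial\Omega)>L\ep_i\qquad\text{and}\qquad\int_{B_{L\ep_i}(x)\cap\Omega}q_i^2\le\ep_i^n/L.
\]
Otherwise, dilation by $1/\ep_i$ and \eqref{E:C1} would produce an entire solution violating \eqref{E:Modica}.

The set where the first condition fails has vanishing energy, by Proposition \ref{P:layer}. The set where the second fails has volume at most $CL^{n+1}\int q_i^2=o(\ep_i)$, by Fubini's theorem, so it has vanishing energy too. The set $\{|u_i|<1-b\}$ has volume at most $C(b)\ep_i$. With \eqref{E:tail} we obtain $\limsup\int_K\xi_i^+\le C(b)\delta+Cb$. Let $\delta\to0$ and then $b\to0$.
\end{proof}

We record some pointwise relations. From the definitions,
\begin{equation}
\label{E:algebra}
-\xi_iI\le S_i\le e_iI,\qquad\tr S_i=(n-1)e_i-\xi_i.
\end{equation}
So Proposition \ref{P:xi} gives $0\le P\le I$ and $\tr P\ge n-1$ at $\mu$-a.e. point. For a unit vector $\bn$ we have $S_i(\bn,\bn)+2\xi_i^+=\ep_i|\nabla u_i-(\partial_\bn u_i)\bn|^2+|\xi_i|$, and therefore
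\begin{equation}
\label{E:excess}
|\xi_i|+|e_i-\ep_i(\partial_\bn u_i)^2|+|S_i-e_i(I-\bn\otimes\bn)|\le C\sqrt{e_i\,\big(S_i(\bn,\bn)+2\xi_i^+\big)}.
\end{equation}

\subsection{Counting sheets}

We will use the next lemma both in Fermi coordinates and in dilated normal coordinates.

\begin{lemma}
\label{L:count}
Let $D\subset\R^{n-1}$ be a ball and $I_i=[t_i^-,t_i^+]$, with $t_i^+-t_i^-\ge\ep_i$. Suppose that on $D\times I_i$ the energies are bounded, $|u_i|\le1$, and \eqref{E:C1} and \eqref{E:tail} hold. Suppose also that $|u_i(\cdot,t_i^\pm)|\to1$ in measure and that
\[
\int_{D\times I_i}|\xi_i|+|e_i-\ep_i(\partial_tu_i)^2|\to0.
\]
Then there are measurable $N_i:D\to\{0,1,2,\dots\}$ such that, in measure on $D$,
\[
\int_{I_i}e_i(\cdot,t)\,dt-N_i\to0\qquad\text{and}\qquad u_i(\cdot,t_i^-)-(-1)^{N_i}u_i(\cdot,t_i^+)\to0.
\]
\end{lemma}

\begin{proof}
Put $m_i=\int_{I_i}e_i\,dt$. Let $N_i(y)$ be the number of zeros of $u_i(y,\cdot)$ in $I_i$, or $0$ if there are infinitely many. Fix a small $b>0$. If $\partial_tu_i$ vanishes at a point of $\{y\}\times I_i$ where $|u_i|\le1-b$, then \eqref{E:C1} gives
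\[
\int_{I_i}\big|\ep_i(\partial_tu_i)^2-2W(u_i)/\ep_i\big|\,dt\ge c(b)>0.
\]
Since $2W(u_i)/\ep_i=e_i-\xi_i$, this happens only for a set of $y$ of vanishing measure. Outside a set of vanishing measure we also have $|u_i(y,t_i^\pm)|>1-b$. For the remaining $y$, the set $\{|u_i(y,\cdot)|<1-b\}$ consists of $N_i(y)$ intervals, on each of which $u_i$ runs monotonically between $-1+b$ and $1-b$. This proves the second claim, and shows that
\[
\int_{\{|u_i(y,\cdot)|<1-b\}}G(u_i)|\partial_tu_i|\,dt=h_bN_i(y),\qquad h_b:=\int_{-1+b}^{1-b}G.
\]
The integrand is the geometric mean of $\ep_i(\partial_tu_i)^2$ and $e_i-\xi_i$, so it differs from $e_i$ by $o(1)$ in $L^1$. By \eqref{E:tail}, the integral of $|m_i-h_bN_i|$ over the remaining $y$ is at most $Cb+o(1)$. As $m_i$ is bounded in $L^1$ and $h_b\to1$ when $b\to0$, the first claim follows.
\end{proof}

\section{Density bounds and integrality in the interior}
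\label{S:interior}

\subsection{Blow-ups}

For small balls $B_r(x)\Subset\Omega\cap U$ we collect all the errors in
\[
\Dcal_i(x,r):=\sup\big\{\delta F_i(X):X\in\mathfrak X_c(B_r(x)),\ |\nabla X|\le1\big\}+\int_{B_r(x)}\Big(\xi_i^++\frac{q_i^2}{\ep_i}\Big).
\]

\begin{lemma}
\label{L:errors}
Let $K\subset\Omega\cap U$ be compact and $k\in\N$. There is $\Lambda_k$ such that, for all large $i$, there are measures $\tau_{i,k}$ and $\beta_{i,k}$ of masses at most $\Lambda_k$ and $1/k$ with
\[
\Dcal_i(x,r)\le r\,\tau_{i,k}(B_r(x))+\beta_{i,k}(B_r(x))
\]
for all balls $B_r(x)\subset K$ of radius less than the injectivity radius.
\end{lemma}

\begin{proof}
There is $\Lambda_k$ such that $|\delta F_i(X)|\le\Lambda_k\sup|X|+\frac1{2k}\sup|\nabla X|$ for all large $i$ and all $X$ supported in $K$. Otherwise there are $i_j\uparrow\infty$ and $X_j$ with $\sup|\nabla X_j|=1$ and $C\ge|\delta F_{i_j}(X_j)|>j\sup|X_j|+\frac1{2k}$, contrary to (H3). By the Hahn-Banach and Riesz theorems, $|\delta F_i(X)|\le\int|X|\,d\tau+\int|\nabla X|\,d\beta$ for measures of masses at most $\Lambda_k$ and $\frac1{2k}$. The fields in the definition of $\Dcal_i$ satisfy $|X|\le r$. It remains to add to $\beta$ the measure $(\xi_i^++q_i^2/\ep_i)\,dv_g\mres K$, whose mass tends to zero.
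\end{proof}

Let $x_i$ lie in a compact subset of $\Omega\cap U$ and let $s_i\to0$, possibly along a subsequence. We call $(x_i,s_i)$ \emph{admissible} if, for every $R>0$,
\[
\mu_i(B_{Rs_i}(x_i))=O(s_i^{n-1})\qquad\text{and}\qquad\Dcal_i(x_i,Rs_i)=o(s_i^{n-1}).
\]
In that case we pass to normal coordinates at $x_i$ and dilate by $1/s_i$. The metrics converge smoothly to the Euclidean one, $\ep_i$ becomes $\ep_i/s_i$, and the energy and the errors are multiplied by $s_i^{1-n}$. Along a subsequence, the dilated $\mu_i$ and $S_i\,dv_g$ converge to measures $\mu_\infty$ and $S_\infty$ on $\R^n$. By admissibility and \eqref{E:algebra},
\begin{equation}
\label{E:limit}
\Div S_\infty=0,\qquad0\le S_\infty\le\mu_\infty I,\qquad\tr S_\infty\ge(n-1)\mu_\infty.
\end{equation}

\begin{lemma}
\label{L:blowup}
Let $(x_i,s_i)$ be admissible.
\begin{itemize}
\item[(i)] The ratio $R^{1-n}\mu_\infty(B_R)$ is nondecreasing in $R$.
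\item[(ii)] Suppose that $\ep_i/s_i\to0$, that $\mu_\infty(B_R)=\theta\omega_{n-1}R^{n-1}$ for all $R$, with $\theta>0$, and that $S_\infty=P_0\mu_\infty$ in $B_\rho$ for a constant matrix $P_0$ and some $\rho\in(0,\infty]$. Then $P_0$ is a hyperplane, $\mu_\infty=\theta\,\Hcal^{n-1}\mres P_0$ in $B_\rho$, and $\theta\in\N$. Moreover, an $L^1_{loc}$ limit $u_\infty$ of the dilated $u_i$ is nonconstant in $B_\rho$ if and only if $\theta$ is odd.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Test \eqref{E:limit} with $X=\phi(|x|/R)x$, where $\phi\ge0$ is nonincreasing, compactly supported and constant near $0$. We get $\int\big((n-1)\phi+\frac{|x|}R\phi'\big)\,d\mu_\infty\le0$. This says that $R^{1-n}\int\phi(|x|/R)\,d\mu_\infty$ is nondecreasing. Let $\phi\uparrow\mathbf 1_{[0,1)}$.

(ii) By \eqref{E:limit}, $P_0\nabla\mu_\infty=0$ in $B_\rho$, $0\le P_0\le I$ and $\tr P_0\ge n-1$. If $P_0$ were invertible, $\mu_\infty$ would be a multiple of Lebesgue measure near $0$, which it is not. So, after a rotation, $P_0$ is the projection onto $\{t=0\}$, where $x=(y,t)$. In $B_\rho$ the measure $\mu_\infty$ is then the product of $dy$ and a measure $\lambda(dt)$, and
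\[
\theta=\int_{(-R,R)}(1-t^2/R^2)^{(n-1)/2}\,d\lambda(t)\qquad\text{for all }R<\rho.
\]
This forces $\lambda=\theta\delta_0$. Since $|Du_\infty|\le2\mu_\infty$, the function $u_\infty$ is constant, equal to $1$ or $-1$, in each half of $B_\rho$.

We keep the notation $u_i,e_i,S_i$ for the dilated objects. They satisfy \eqref{E:C1}, and the proof of Lemma \ref{L:tail} applies to them without change. As $S_\infty(\partial_t,\partial_t)=0$ in $B_\rho$, the left hand side of \eqref{E:excess} with $\bn=\partial_t/|\partial_t|$ tends to zero locally in $L^1(B_\rho)$.

Fix $r<\rho/4$ and $0\le\chi\in C^1_c(-2r,2r)$ with $\chi=1$ on $[-r,r]$. Put $m_i(y)=\int\chi(t)e_i(y,t)\,dt$. Testing with the horizontal fields $X=\chi(t)Y(y)$ and using admissibility, we get $\bd(m_i,B'_{2r})\to0$. By Lemma \ref{L:constancy}(i), $m_i\to\theta$ in $L^1(B'_r)$. Along a subsequence, we can choose $a\in(0,r)$ such that $u_i(\cdot,\pm a)$ converge in $L^1(B_r')$ to the two values of $u_\infty$. The energy in $B_r'\times\{a\le|t|\le2r\}$ tends to zero. Lemma \ref{L:count} on $B'_r\times[-a,a]$ now shows that $\theta$ is an integer and that the two values differ by the factor $(-1)^\theta$.
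\end{proof}

\subsection{Lower density bound}

Let $\Theta^*(x)$ and $\Theta_*(x)$ be the upper and lower limits of $\mu(B_r(x))/(\omega_{n-1}r^{n-1})$ as $r\to0$. The following proposition is the main step of the interior theory.

\begin{proposition}
\label{P:lower}
$\Theta^*>0$ at $\mu$-a.e. point of $\Omega\cap U$.
\end{proposition}

\begin{proof}
Suppose not. By Egorov's theorem there is a compact set $Z$ with $\mu(Z)=4m>0$ on which $r^{1-n}\mu(B_r(x))\to0$ uniformly. We may assume that $Z$ lies in the interior of a compact set $K\subset\Omega\cap U$ contained in a chart.

\emph{Step 1: choice of points.} Choose $r_k\to0$ with $r_k\Lambda_k\le1/k$, and let $Z_k$ be the open $r_k$-neighborhood of $Z$. Each ball $B_{r_k}(x)$ with $x\in Z_k$ lies in one of finitely many balls of radius $3r_k$ centered on $Z$. So we can choose $i=i(k)$ so large that Lemma \ref{L:errors} applies and, after relabelling so that $i=k$,
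\begin{equation}
\label{E:sparse}
\ep_i\le r_i,\qquad\mu_i(Z_i)\ge3m,\qquad\sup_{x\in Z_i}r_i^{1-n}\mu_i(B_{r_i}(x))\to0.
\end{equation}
Let $\osc_i$ be the quantity in Lemma \ref{L:square}, computed in the chart, for the measure $\mu_i\mres K$ and the bounded matrix $S_i/e_i$. We claim that there are constants $b,C>0$ and, for large $i$, points $x_i\in Z_i$ with
\begin{equation}
\label{E:good}
\begin{gathered}
\Dcal_i(x_i,s)\le i^{-1/2}\mu_i(B_s(x_i))\quad\text{for all }s\le r_i,\\
|u_i(x_i)|<1-b,\qquad\sum_j\osc_i(x_i,2^{-j})^2\le C.
\end{gathered}
\end{equation}
Indeed, $r_i\tau_{i,i}+\beta_{i,i}$ has mass at most $2/i$. By the Besicovitch theorem, the first condition fails on a set of $\mu_i$-measure $O(i^{-1/2})$. By Lemmas \ref{L:tail} and \ref{L:square}, each of the other two fails on a set of measure at most $m$, if $b$ is small and $C$ is large. Since $\mu_i(Z_i)\geq 3m$, the claim follows.

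\emph{Step 2: a long range of scales with constant ratio.} Consider the continuous function $\theta_i(s):=\mu_i(B_s(x_i))/(\omega_{n-1}s^{n-1})$. By \eqref{E:C1} and $|u_i(x_i)|<1-b$, we have $\theta_i(\ep_i)\ge\theta$ for some fixed $\theta\in(0,1)$. By \eqref{E:sparse}, $\theta_i(r_i)\to0$. Let $s_i$ be the largest $s\in[\ep_i,r_i]$ with $\theta_i(s)=\theta$. Then $\theta_i\le\theta$ on $[s_i,r_i]$. Also $r_i/s_i\to\infty$, because $\theta_i(r_i)\ge\theta(s_i/r_i)^{n-1}$.

By \eqref{E:good}, the sequence $(x_i,s_i)$ is admissible. Its limit satisfies $\mu_\infty(\overline{B_1})\ge\theta\omega_{n-1}$, and $\mu_\infty(B_R)\le\theta\omega_{n-1}R^{n-1}$ for $R>1$. By Lemma \ref{L:blowup}(i), equality holds for all $R>1$. Hence $\theta_i(Rs_i)\to\theta$ locally uniformly in $R>1$. So there are $R_i\to\infty$ with $R_i^3s_i\le r_i$ such that $\theta_i\to\theta$ uniformly on $[2s_i,R_i^3s_i]$.

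\emph{Step 3: a flat scale.} The number of powers of $2$ in $[R_is_i,R_i^2s_i]$ tends to infinity. By \eqref{E:good}, we can choose one of them, $t_i$, with $\osc_i(x_i,t_i)\to0$. The sequence $(x_i,t_i)$ is admissible, $\ep_i/t_i\to0$, and its limit satisfies $\mu_\infty(B_R)=\theta\omega_{n-1}R^{n-1}$ for all $R>0$. After dilation, the transition maps from the chart to normal coordinates converge to a linear isomorphism. Thus $\osc_i(x_i,t_i)\to0$ implies that $S_\infty=P_0\mu_\infty$ near the origin, with $P_0$ constant. Lemma \ref{L:blowup}(ii) gives $\theta\in\N$, a contradiction.
\end{proof}

\subsection{Rectifiability and integrality}

\begin{proposition}
\label{P:interior}
The measure $\mu\mres\Omega$ is integer rectifiable, and $P(x)$ is its approximate tangent plane at $\mu$-a.e. $x\in\Omega\cap U$. Up to an $\Hcal^{n-1}$-null set, its density is odd exactly on $M$.
\end{proposition}

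\begin{proof}
We work in the interior of a compact set $K\subset\Omega\cap U$. Along a subsequence, $\tau_{i,k}\to\tau_k$ and $\beta_{i,k}\to\beta_k$ for every $k$. At $\mu$-a.e. point the derivatives $d\tau_k/d\mu$ are finite and $\inf_kd\beta_k/d\mu=0$, because $\beta_k$ has mass at most $1/k$. So $\mu$-a.e. $x$ is a Lebesgue point of $P$ and satisfies
\begin{equation}
\label{E:typical}
\lim_{r\to0}\ \limsup_{i\to\infty}\frac{\Dcal_i(x,r)}{\mu(\overline{B_r(x)})}=0.
\end{equation}
We call such points typical.

\emph{Step 1: $\mu\ll\Hcal^{n-1}$.} Suppose that $Z$ is compact, $\Hcal^{n-1}(Z)=0$ and $\mu(Z)>0$. Almost every $x\in Z$ is typical, is a $\mu$-density point of $Z$, and satisfies $\liminf_{r\to0}r^{-n}\mu(B_r(x))>0$. Fix such an $x$. The last property gives $r_j\to0$ with $\mu(B_{4r_j}(x))\le4^{n+1}\mu(B_{r_j}(x))$. Let $\mu^j$ be the dilation of $\mu$ by $1/r_j$ about $x$, normalized by $\mu^j(B_1)=1$. Since $x$ is typical, $\int\langle P(x),\nabla X\rangle\,d\mu^j\to0$ uniformly over $X\in C^1_c(B_3;\R^n)$ with $|\nabla X|\le1$.

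Choose orthonormal coordinates $(y,t)$ in which $\partial_t$ is an eigenvector for the least eigenvalue of $P(x)$. The other eigenvalues are at least $\frac12$, so the restriction $P'$ of $P(x)$ to $\{t=0\}$ is invertible. Let $0\le\chi\in C^1_c(-2,2)$ equal $1$ on $[-1,1]$. For $X=\chi(t)(P')^{-1}Y(y)$ we have $\langle P(x),\nabla X\rangle=\chi\Div Y$. Hence the projections $m_j$ of $\chi\mu^j$ onto $\{t=0\}$ satisfy the hypotheses of Lemma \ref{L:constancy}(i) in $B_2'$. But $m_j$ gives mass at least $1-o(1)$ to a Lebesgue null subset of $B'_1$, which comes from the projection of the dilated $Z$. This contradicts that lemma.

The set $\{\Theta^*=\infty\}$ is $\Hcal^{n-1}$-null. With Proposition \ref{P:lower}, we conclude that $0<\Theta^*<\infty$ at $\mu$-a.e. point.

\emph{Step 2: the density exists.} Fix a typical $x$ with $0<\Theta^*(x)<\infty$. Let $\mathcal T$ be the set of limits, as $r\to0$, of the dilations of $\mu$ by $1/r$ about $x$, multiplied by $r^{1-n}$. This set is compact and invariant under the same rescalings. By \eqref{E:typical} and a diagonal argument, each $\mu_\infty\in\mathcal T$ arises from an admissible sequence $(x,s_i)$ with $\ep_i/s_i\to0$ and $S_\infty=P(x)\mu_\infty$.

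Suppose that $\Theta_*(x)<\theta<\Theta^*(x)$, where $\theta$ is not an integer. Take $r_j\to0$ along which the density ratio of closed balls tends to $\Theta_*(x)$. Let $s_j<r_j$ be the largest radius below $r_j$ at which this ratio is at least $\theta$. Along a subsequence, $r_j/s_j\to R_0\in(1,\infty]$ and the scales $s_j$ produce some $\mu_\infty\in\mathcal T$. By Lemma \ref{L:blowup}(i), $\mu_\infty(B_R)\ge\theta\omega_{n-1}R^{n-1}$ for $R>1$. If $R_0$ were finite, we would also have $\mu_\infty(B_{R_0})\le\Theta_*(x)\omega_{n-1}R_0^{n-1}$, which is impossible. So $R_0=\infty$, and the choice of $s_j$ gives $\mu_\infty(B_R)=\theta\omega_{n-1}R^{n-1}$ for all $R>1$. A blow-down of $\mu_\infty$ belongs to $\mathcal T$ and satisfies this identity for all $R>0$, contrary to Lemma \ref{L:blowup}(ii).

\emph{Step 3: conclusion.} Thus $\Theta(x)=\Theta_*(x)=\Theta^*(x)$ exists, and Lemma \ref{L:blowup}(ii) applies with $\rho=\infty$ to every element of $\mathcal T$. It shows that $\Theta(x)\in\N$, that $P(x)$ is a hyperplane, and that $\mathcal T=\{\Theta(x)\Hcal^{n-1}\mres P(x)\}$. A Radon measure with an approximate tangent plane of positive finite multiplicity almost everywhere is rectifiable \cite[Theorem 11.8]{Simon}.

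At $\Hcal^{n-1}$-a.e. $x$, and hence at $\mu$-a.e. $x$, the dilations of $u$ converge in $L^1_{loc}$ to a function which is nonconstant exactly when $x\in M$. We can choose the diagonal sequence so that this function is $u_\infty$. Lemma \ref{L:blowup}(ii) then gives the parity at $\mu$-a.e. point. This suffices, since $\Hcal^{n-1}\mres M\le\mu$.
\end{proof}

\section{Integrality up to the boundary}
\label{S:boundary}

\begin{proposition}
\label{P:boundary}
We have $\mu\mres\partial\Omega=N\,\Hcal^{n-1}\mres\partial\Omega$, where $N$ takes values in $\{0,1,2,\dots\}$, and $\tilde u=(-1)^NTu$ almost everywhere. Moreover, $P=I-\nu\otimes\nu$ at $\mu$-a.e. point of $\partial\Omega\cap U$.
\end{proposition}

\begin{proof}
We work in Fermi coordinates over a coordinate ball $D\Subset\partial\Omega\cap U$, which we shrink when necessary. Along a subsequence, $u_i(\cdot,t)\to u(\cdot,t)$ in $L^1(D)$ for almost every $t$. Also $u(\cdot,t)\to Tu$ as $t\to0$ outside a null set. So we can choose levels $\delta_i\ge\ep_i$, tending to zero slowly, such that
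\[
u_i(\cdot,\delta_i)\to Tu\ \text{ in }L^1(D),\qquad\mu_i\mres\{t<\delta_i\}\to\mu\mres\partial\Omega.
\]
For any $\delta_i'\ge\delta_i$ tending to zero, every limit of $\mu_i\mres\{t\le2\delta_i'\}$ is at most $\mu\mres\partial\Omega$. Therefore
\begin{equation}
\label{E:gap}
\mu_i(D\times[\delta_i,2\delta_i'])\to0.
\end{equation}
Fix $\chi\in C^1_c(-2,2)$ with $\chi=1$ on $[-1,1]$, and put $m_i(y)=\int_0^{\delta_i}e_i(y,t)\,dt$.

\emph{Step 1: normal variations.} For $0\le\zeta\in C^1_c(D)$, apply (H3) to $X_i=\zeta(y)\,t\,\chi(t/\delta_i)\partial_t$. This field vanishes on $\partial\Omega$, and $\nabla X_i=\zeta\,\partial_t\otimes\partial_t+O(\delta_i)$ for $t<\delta_i$. With \eqref{E:gap} we get $\int_{\{t<\delta_i\}}\zeta S_i(\partial_t,\partial_t)\to0$. By Proposition \ref{P:xi} and \eqref{E:excess},
\begin{equation}
\label{E:flat}
\int_{D\times(0,\delta_i)}|\xi_i|+|e_i-\ep_i(\partial_tu_i)^2|+|S_i-e_i(I-\partial_t\otimes\partial_t)|\to0.
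\end{equation}
This identifies $P$ on $\partial\Omega$.

\emph{Step 2: tangential variations.} Let $Y_i$ be $C^1$ fields supported in a fixed compact subset of $D$, with $Y_i\to0$ uniformly and $|\nabla Y_i|\le C$. Put $\delta_i'=\max\{\delta_i,\sup|Y_i|\}$. Then (H3) applies to $X_i=\chi(t/\delta_i')Y_i(y)$. By \eqref{E:gap} and \eqref{E:flat}, it reads
\[
\int_D\big(m_i+\sigma(u_i(\cdot,0))\big)\Div_{\partial\Omega}Y_i\,d\Hcal^{n-1}\to0.
\]
In coordinates, $\Div_{\partial\Omega}Y\,d\Hcal^{n-1}=\sum_a\partial_a(JY^a)\,dy$, where the area element $J$ is smooth and positive. The function in brackets becomes nonnegative after adding a constant. By Lemma \ref{L:constancy}(ii), a subsequence of $m_i+\sigma(u_i(\cdot,0))$ converges in $L^1(D)$.

\emph{Step 3: counting.} By \eqref{E:flat} and Proposition \ref{P:layer}, Lemma \ref{L:count} applies on $D\times[0,\delta_i]$. It gives $m_i-N_i\to0$ and $u_i(\cdot,0)-(-1)^{N_i}Tu\to0$ in measure. By Step 2, $N_i+\sigma((-1)^{N_i}Tu)$ converges in measure. Since $|\sigma(1)-\sigma(-1)|\le c_0$, the function $k\mapsto k+\sigma((-1)^kTu)$ increases by at least $1-c_0$ from one integer to the next. Hence $N_i$ converges in measure to an integer-valued function $N$. It follows that $u_i(\cdot,0)\to(-1)^NTu$ in $L^1(D)$, and then from Step 2 that $m_i\to N$ in $L^1(D)$. The measures $m_i\,\Hcal^{n-1}$ converge to $\mu\mres\partial\Omega$ on $D$, which finishes the proof.
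\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We return to the original sequence $u_i$. The set $U'$ in Proposition \ref{P:regularization} was arbitrary, so Propositions \ref{P:xi}, \ref{P:interior} and \ref{P:boundary} hold for this sequence in all of $U$. Thus $\mu$ is integer rectifiable, its density has the parity stated in (3), and $P(x)$ is its tangent plane at $\mu$-a.e. $x$.

The traces of $\bar u_i$ lie in $[-1,1]$ and their weak limit $\tilde u$ has values $\pm1$, so they converge strongly. By Step 1 of Proposition \ref{P:regularization}, so do the traces of $u_i$.

Let $\xi_\infty\le\mu$ be a weak limit of $|\xi_i|\,dv_g$. By \eqref{E:algebra} and Proposition \ref{P:xi}, $P\mu\ge\xi_\infty I$. Since $P$ has a kernel almost everywhere, $\xi_\infty=0$. On $\{\nabla u_i=0\}$ we have $e_i=|\xi_i|$, so $\|V\|=\mu$. This proves (1).

Where $\bn=\nabla u_i/|\nabla u_i|$ is defined, $S_i=e_i(I-\bn\otimes\bn)-\xi_i\,\bn\otimes\bn$. Hence the disintegration $V=\mu\otimes V_x$ satisfies $\int\Pi\,dV_x(\Pi)=P(x)$ for $\mu$-a.e. $x$. Evaluating both quadratic forms on the normal to $P(x)$ shows that $V_x$ is concentrated at $P(x)$. So $V$ is the integral varifold determined by $\mu$, which proves (2) and (3).

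Finally, for $X\in\mathfrak X_c^{tan}(U)$ we have $\delta F_i(X)\to\int\langle P,\nabla X\rangle\,d\mu+\int_{\partial\Omega}\sigma(\tilde u)\Div_{\partial\Omega}X$. Since $\int_{\partial\Omega}\Div_{\partial\Omega}X=0$, this is (4).
\end{proof}

\end{document}
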